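\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\newcommand{\Tr}{{\rm Tr}}

\title{Adjoint forms and a generic Torelli theorem for hypersurfaces among all varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

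\begin{abstract}
We show that a very general hypersurface $X\subset\PP^{n+1}$ of large degree, $n\geq2$, is determined by its rational Hodge structure among all smooth projective varieties: every smooth projective $n$-fold $Y$ with $H^n(Y,\Q)\cong H^n(X,\Q)$ admits a birational morphism onto $X$. The morphism is constructed from wedge products of holomorphic forms on a first order deformation of $Y$. These products are controlled by a symmetrizer lemma for higher syzygies.
\end{abstract}

\section{Introduction}

Let $X\subset\PP^{n+1}$ be a smooth complex hypersurface of degree $d$. The Torelli problem asks whether $X$ can be recovered from the Hodge structure on its middle cohomology. The basic result is due to Donagi \cite{donagi}. We quote it with rational coefficients, as in Voisin's paper \cite[Theorem 0.2]{voisin}, and only in the range that we need.

\begin{theo}\label{theodonagi}
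Let $n\geq2$, $d>\max(n+2,6)$, and let $X$ be very general. If $X'\subset\PP^{n+1}$ is a smooth hypersurface of degree $d$ and the Hodge structures $H^n(X',\Q)_{\rm prim}$ and $H^n(X,\Q)_{\rm prim}$ are isomorphic, then $X'\cong X$.
\end{theo}

Donagi's method misses three infinite series of pairs $(d,n)$. Cox and Green \cite{coxgreen} treated the sextic series. Voisin \cite{voisin} introduced Schiffer variations of hypersurfaces and reduced the remaining cases to a finite list. Lin and Zhang \cite{linzhang} have recently completed the case where $d$ does not divide $n+2$.

In all these results, the second variety is assumed from the start to be a hypersurface, and the proofs compare two Jacobian rings. They leave open the following question.

\vspace{0.3cm}

{\it Does the Hodge structure of a very general hypersurface distinguish it from every other variety?}

\vspace{0.3cm}

For curves, Torelli's theorem places no restriction on the second curve, and neither do its versions up to isogeny in \cite{bardellipirola}, \cite{mnp}, \cite{naranjopirola}. In higher dimension there is in general no theta divisor, and no description of the varieties with given Hodge numbers. One has to construct a map to projective space on a variety about which nothing is known except its Hodge structure. We do this when the degree is large.

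\begin{theo}\label{theomain}
For each $n\geq2$ there is an integer $d_0(n)$ with the following property. Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d\geq d_0(n)$. Let $Y$ be any smooth projective variety of dimension $n$ such that
$$H^n(Y,\Q)\cong H^n(X,\Q)$$
as Hodge structures. Then there exists a birational morphism $Y\rightarrow X$.
\end{theo}

The isomorphism is not required to respect the integral lattices, the cup-products or any polarization. No assumption is made on the other cohomology groups of $Y$ or on its canonical bundle.

\begin{coro}\label{coromain}
Let $X$ be as in Theorem \ref{theomain}.

(1) A connected compact K\"ahler manifold $Y$ such that the Hodge structures $H^i(Y,\Q)$ and $H^i(X,\Q)$ are isomorphic for all $i$ is isomorphic to $X$.

(2) A smooth projective variety having the same class as $X$ in the Grothendieck ring $K_0({\rm Var}_\C)[\mathbb{L}^{-1}]$, or the same rational Chow motive, is isomorphic to $X$.

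(3) If $n=2$, a smooth projective surface whose rational transcendental Hodge structure is isomorphic to that of $X$ is birational to $X$.
\end{coro}

Theorem \ref{theomain} is deduced from the next statement. It shows in particular that the Hodge classes on $X\times Y$ which are involved are algebraic.

\begin{theo}\label{theomap}
Let $X$ be as in Theorem \ref{theomain}. Let $Y$ be a smooth projective variety of dimension $n$ with $h^{n,0}(Y)\leq h^{n,0}(X)$, and let
$$\phi:H^n(X,\Q)_{\rm prim}\rightarrow H^n(Y,\Q)$$
be a nonzero morphism of Hodge structures. Then there exist a surjective morphism $\psi:Y\rightarrow X$ and $c\in\Q^*$ such that $\phi=c\,\psi^*$.
\end{theo}

\begin{rema}{\rm Some assumption on $h^{n,0}(Y)$ is necessary. Take for $Y$ a general complete intersection of dimension $n$ in $X\times X$, and $\phi={\rm pr}_1^*+{\rm pr}_2^*$. The forms in $\phi(H^{n,0}(X))$ send the general point of $Y$ to a point of a secant line of the canonical image of $X$ which does not lie on that image. Hence $\phi$ is not a multiple of a pull-back.}
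\end{rema}

\begin{rema}{\rm Some assumption on $d$ is also necessary, as isogenies of $K3$ surfaces show for $(d,n)=(4,2)$. Our proof is effective, but the value of $d_0(n)$ that it gives is very large and we have not tried to compute it. It says nothing about special hypersurfaces, nor about the low degree cases left open in \cite{voisin}.}
\end{rema}

Let us describe the proof of Theorem \ref{theomap}. The first step is the one used in \cite[Section 1.1]{voisin}: as $X$ is very general, $(Y,\phi)$ deforms with $X$. Let $f$ be the equation of $X$. We restrict to the deformations
\begin{equation}\label{eqsubfamily}
f+Pw,
\end{equation}
where $P$ is a fixed polynomial of degree $n+2$ and $w$ varies. Through $\phi$, the syzygies between the polynomials $w$ and the partial derivatives of $f$ produce holomorphic forms along $Y$ on the total space of its deformation. One of these forms, $\eta$, has degree $n+1$. Wedging $\eta$ with the forms of complementary degree gives sections of $K_Y$. By the assumption on $h^{n,0}(Y)$, these sections correspond again to polynomials. We obtain in this way a linear map $\mu$ from syzygies to polynomials. Although $Y$ is unknown, $\mu$ satisfies an equation which involves only the Jacobian ring of $f$, and we solve this equation in Proposition \ref{propsymm}.

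The solution implies that the infinitesimal invariant of $\phi$ at a general point $y\in Y$, restricted to suitable isotropic spaces of deformations, is supported at a single point $\psi(y)\in\PP^{n+1}$. We choose these isotropic spaces in a complete family, all of whose members satisfy a vanishing theorem of Nori type. This turns the pointwise statement into an identity in $H^n(Y,\cO_Y)$. The identity forces $\psi(Y)$ to be a hypersurface of degree $d$, and only at this stage do we use Theorem \ref{theodonagi}.

Several ingredients have well-known ancestors. Lifting forms to a first order deformation and wedging them is the adjoint construction of Collino and Pirola \cite{collinopirola}, developed in \cite{pirolazucconi} and \cite{rizzizucconi}. The infinitesimal invariant at $y$ is modelled on Voisin's invariant of zero-cycles \cite{voisinzero}, although no cycle is given here. The vanishing statements are in the spirit of \cite{nori}, and Proposition \ref{propsymm} is a higher analogue of the symmetrizer lemma of \cite{donagi}, \cite{donagigreen}.

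Section \ref{secgeneral} contains the preliminaries on very general hypersurfaces. Section \ref{secsyz} is purely algebraic and does not involve $Y$. The adjoint forms and the map $\psi$ are constructed in Section \ref{secadjoint}, and the theorems are proved in Section \ref{secproof}.

\section{Very general hypersurfaces and their Hodge structure}\label{secgeneral}

\subsection{Notation and standard facts}

We fix $n\geq2$ and put
$$N=n+2,\qquad \kappa=d-N,\qquad \PP=\PP^{n+1},\qquad S=\C[X_0,\ldots,X_{n+1}].$$
A \emph{constant} is a number independent of $d$, $f$ and $Y$. A quantity is \emph{bounded} if its absolute value is at most a constant. The degree $d$ is always assumed large with respect to the constants which occur.

Let $f\in S^d$ define the smooth hypersurface $X$, let $J$ be its Jacobian ideal and $R=S/J$. Thus $R^b=S^b$ for $b\leq d-2$. We write $H=H^n(X,\Q)_{\rm prim}$. Griffiths' residues give $H^{n,0}=S^\kappa$ and $H^{n-1,1}=R^{\kappa+d}$. The infinitesimal variation of Hodge structure
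\begin{equation}\label{eqivhs}
S^d\otimes H^{n,0}\rightarrow H^{n-1,1}
\end{equation}
is, up to a nonzero factor, the multiplication map \cite{cagri}. By Macaulay's theorem, the elements of $S^d$ acting trivially are those of $J^d$.

For a graded $S$-module $M$, multiplication by the variables defines the Koszul differential
$$t\wedge:\bw^i\C^N\otimes M^b\rightarrow\bw^{i+1}\C^N\otimes M^{b+1}.$$
Its cohomology $K^{i,b}(M)$ is the part of degree $b+N-i$ of ${\rm Tor}^S_{N-i}(M,\C)$. It vanishes for $i<N$ if $M$ is free. As $R$ is a complete intersection,
\begin{equation}\label{eqkoszul}
K^{i,b}(R)=0\quad\mbox{unless } b=(N-i)(d-2).
\end{equation}
For general $f$ and $i=0,1$, we have by \cite[Lemma 1.6]{voisin}:
\begin{equation}\label{eqlefschetz}
X_i^l:R^k\rightarrow R^{k+l}\ \mbox{ is injective if } 2k+l\leq N(d-2).
\end{equation}

For very general $f$, the Hodge structure $H$ is simple and its endomorphism ring is $\Q$, because the monodromy is big (see \cite{peterssteenbrink}). Hence a nonzero morphism of Hodge structures $\phi:H\rightarrow H^n(Y,\Q)$, with $Y$ compact K\"ahler of dimension $n$, is injective and satisfies
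\begin{equation}\label{eqsimilitude}
\langle\phi(a),\phi(b)\rangle_Y=c_\phi\langle a,b\rangle_X
\end{equation}
for some $c_\phi\in\Q$. Taking $a$ of type $(n,0)$ and $b=\overline a$ shows that $c_\phi>0$.

We also recall some properties of Castelnuovo--Mumford regularity. For (i), see \cite[Section 1.8]{lazarsfeld}. Statements (ii) and (iii) follow by tensoring with the Koszul complexes of $S^1$ and of the space $\mathfrak m_x\subset S^1$ of linear forms vanishing at a point $x$.

\begin{lemm}\label{lereg}
Let $\mathcal V$ be an $m$-regular vector bundle on $\PP$.

(i) $\bw^p\mathcal V$ is $pm$-regular. For $a\geq m$, $\mathcal V(a)$ is globally generated and has no higher cohomology.

(ii) For $a\geq m+2$, the following sequence is exact:
$$\bw^2S^1\otimes H^0(\mathcal V(a-2))\rightarrow S^1\otimes H^0(\mathcal V(a-1))\rightarrow H^0(\mathcal V(a))\rightarrow0.$$

(iii) For $a\geq m+1$, the space of sections of $\mathcal V(a)$ vanishing at $x$ is $\mathfrak m_x\cdot H^0(\mathcal V(a-1))$.
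\end{lemm}

\subsection{Deforming a morphism of Hodge structures}

\begin{lemm}\label{lespread}
Let $f$ be very general, let $Y$ be smooth projective and let $\phi:H\rightarrow H^n(Y,\Q)$ be a morphism of Hodge structures. There exist a smooth connected quasi-projective variety $B$, a point $0\in B$, an \'etale morphism $B\rightarrow S^d$ sending $0$ to $f$, and a smooth projective family $\cY\rightarrow B$ with fiber $Y$ at $0$, such that the induced family of hypersurfaces $\cX\rightarrow B$ is smooth and $\phi$ extends to a morphism of variations of Hodge structure over $B$.
\end{lemm}

\begin{proof}
Smooth projective varieties form countably many algebraic families. By the theorem of Cattani, Deligne and Kaplan \cite{cdk}, the triples $(f,Y,\phi)$ are therefore parameterized by countably many algebraic varieties, over each of which $\phi$ is flat. We partition them into smooth connected quasi-projective pieces whose projection to $S^d$ is either smooth or not dominant. A very general $f$ lies in the image of no piece of the second kind. We take for $B$ a slice, transverse to the fiber over $f$, in the piece containing the given triple.
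\end{proof}

The same argument extends Theorem \ref{theodonagi} to singular hypersurfaces.

\begin{lemm}\label{lesingular}
Let $f$ be very general. Let $Z\subset\PP$ be an integral hypersurface of degree $\leq d$, and assume that $H$ embeds as a Hodge structure in $H^n(\widetilde Z,\Q)$ for a desingularization $\widetilde Z$ of $Z$. Then $Z\cong X$.
\end{lemm}

\begin{proof}
As $h^{n,0}(\widetilde Z)\geq\dim S^\kappa$, the degree of $Z$ is $d$ and $Z$ is not uniruled. In particular its equation has finite stabilizer in ${\rm GL}(N)$. By Theorem \ref{theodonagi}, it suffices to show that $Z$ is smooth.

Suppose that it is not. We repeat the previous proof with the families of desingularizations of singular integral hypersurfaces of degree $d$. We get an \'etale morphism $B\rightarrow S^d$, $b\mapsto f_b$, and a morphism $b\mapsto g_b$ from $B$ to the discriminant in $S^d$, such that $H^n(X_{f_b},\Q)_{\rm prim}$ embeds in the cohomology of a desingularization of $Z_b=\{g_b=0\}$. Consider
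$${\rm GL}(N)\times B\rightarrow S^d,\qquad(\gamma,b)\mapsto\gamma\cdot g_b.$$
A fiber of this map projects to $B$ with finite fibers. Along it, $Z_b$ is isomorphic to a fixed variety. So $H^{n,0}(X_{f_b})$ is the image of the space $H^{n,0}$ of a fixed Hodge structure under a linear map defined over $\Q$. It thus takes countably many values in a flat trivialization, and is locally constant. By (\ref{eqivhs}), the fiber has dimension at most $\dim J^d=N^2$. The map is therefore dominant. This is absurd, since its image lies in the discriminant.
\end{proof}

\section{Syzygy bundles and the Jacobian ideal}\label{secsyz}

Let $W=S^\kappa$. For $\theta=(\theta_0,\ldots,\theta_{n+1})$, write $\theta f=\sum\theta_i\,\partial f/\partial X_i$. Given a linear map $F\rightarrow W$, we define a vector bundle $\cG_F$ on $\PP$ by the exact sequence
\begin{equation}\label{eqG}
0\rightarrow\cG_F\rightarrow (F\otimes\cO)\oplus\cO(-n-1)^N\rightarrow\cO(\kappa)\rightarrow0,\qquad(w,\theta)\mapsto w+\theta f.
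\end{equation}
It is an extension of $F\otimes\cO$ by $\cG_0$. The cohomology sequence of (\ref{eqG}) gives at once:

\begin{lemm}\label{leregG}
If $k\geq n$ and $F\otimes S^k\rightarrow R^{\kappa+k}$ is surjective, then $\cG_F$ is $(k+1)$-regular.
\end{lemm}

For $F=W$, we write $\cG=\cG_W$ and denote by $\cD$ the middle term of (\ref{eqG}). The bundle $\cG$ is $(n+1)$-regular. We put
$$G^p_a=H^0(\PP,(\bw^p\cG)(a)).$$
We fix a basis $(w_\nu)$ of $W$, and denote by $\iota_\nu$ the contraction on the left with the corresponding element of the dual basis. It acts on the exterior algebra of any bundle mapping to $W\otimes\cO$.

\subsection{A symmetrizer lemma for higher syzygies}

\begin{prop}\label{propsymm}
Let $\mu:G^{n+1}_\kappa\rightarrow S^\kappa$ be a linear map such that
\begin{equation}\label{eqcocycle}
\sum_\nu w_\nu\,\mu(\iota_\nu s)=0\ \mbox{ in }R^{2\kappa},\quad\mbox{for all }s\in G^{n+2}_\kappa.
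\end{equation}
Then there exist a linear form $z$ on $G^n_\kappa$ and a section $\zeta\in H^0(\PP,\bw^{n+1}\cD^*)$ such that
\begin{equation}\label{eqmu}
\mu(s)=\sum_\nu z(\iota_\nu s)\,w_\nu+\langle\zeta,s\rangle.
\end{equation}
\end{prop}

\begin{proof}
Throughout the proof, $p\leq n+2$ and $a-\kappa$ is bounded, so that Lemma \ref{lereg} applies to $(\bw^p\cG)(a)$. The letter $c$ stands for an arbitrary constant. Put
$$C^p_{a,b}={\rm Hom}(G^p_a,R^b),\qquad \partial:C^p_{a,b}\rightarrow C^{p+1}_{a,b+\kappa},\quad(\partial\gamma)(s)=\sum_\nu w_\nu\gamma(\iota_\nu s).$$
Then $\partial^2=0$. Let $Z^p_{a,b}\subset C^p_{a,b}$ be the kernel of $\partial$. The variables act on the target and on the source:
$$t_i:C^p_{a,b}\rightarrow C^p_{a,b+1},\ \ (t_i\gamma)(s)=X_i\gamma(s),\qquad \xi_i:C^p_{a,b}\rightarrow C^p_{a-1,b},\ \ (\xi_i\gamma)(s)=\gamma(X_is).$$
These operators commute with each other and with $\partial$. They give two anticommuting Koszul differentials $t\wedge$ and $\xi\wedge$. We let $\delta=t\wedge\xi$, with components $\delta_{ij}=t_i\xi_j-t_j\xi_i$.

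Let $L^p_j=H^0((\bw^p\cD^*)(j))$. The $S$-module $\bigoplus_jL^p_j$ is free, and $L^p_j=0$ for $j<-p(n+1)$. Contraction defines a map
\begin{equation}\label{eqlocal}
L^p_{b-a}\rightarrow C^p_{a,b}.
\end{equation}
Its image lies in $Z^p_{a,b}$. Indeed, by (\ref{eqG}), the operator $\sum w_\nu\iota_\nu$ on $\bw^{p+1}\cG$ is a combination of contractions whose coefficients are the $\partial f/\partial X_i$.

\begin{claim}\label{claimlocal}
For $b\leq\kappa+c$, the map (\ref{eqlocal}) is injective and its image is ${\rm Ker}\,\delta$.
\end{claim}

\begin{proof}
The kernel of $\bw^p\cD^*\rightarrow\bw^p\cG^*$ is $(\bw^{p-1}\cG^*)(-\kappa)$. After twisting by $b-a$, it has no $H^0$ and no $H^1$, by Serre duality and Lemma \ref{lereg}(i). So $L^p_{b-a}=H^0((\bw^p\cG^*)(b-a))$. If an element of this space maps to $0$ in $C^p_{a,b}$, it also maps to $0$ in $C^p_{a-1,b-1}$, by (\ref{eqkoszul}) with $i=0$. After a bounded number of steps we have $b\leq d-2$, and injectivity follows from global generation.

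The image is clearly killed by $\delta$. Conversely, let $t\wedge\xi\gamma=0$. By (\ref{eqkoszul}) with $i=1$, there is $\gamma'\in C^p_{a-1,b-1}$ with
\begin{equation}\label{eqlinear}
\gamma(X_is)=X_i\gamma'(s)\quad\mbox{for all } i \mbox{ and } s.
\end{equation}
Assume first $b\leq d-2$. By (\ref{eqlinear}) and Lemma \ref{lereg}(iii), the polynomial $\gamma(s)$ vanishes wherever $s$ does. So $\gamma$ comes from a bundle map $(\bw^p\cG)(a)\rightarrow\cO(b)$, as required. In general, $t_i\delta\gamma'=\xi_i\delta\gamma=0$ for all $i$, hence $\delta\gamma'=0$. By induction on $b$, $\gamma'$ comes from an element of $L^p_{b-a}$, and by (\ref{eqlinear}) $\gamma$ comes from the same element.
\end{proof}

\begin{claim}\label{claimdivide}
Let $b\leq c$, and let ${\bf z}\in\bw^2\C^N\otimes C^p_{a,b}$ satisfy $t\wedge{\bf z}=\xi\wedge{\bf z}=0$. Then ${\bf z}=\delta z$ for some $z\in C^p_{a+1,b-1}$.
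\end{claim}

\begin{proof}
We use induction on $b$, the case $b<0$ being trivial. By (\ref{eqkoszul}) with $i=2$, we have ${\bf z}=t\wedge u$ with $u\in\C^N\otimes C^p_{a,b-1}$. The element $\xi\wedge u$ is again killed by $t\wedge$ and $\xi\wedge$. By induction, $\xi\wedge u=\delta y=-\xi\wedge ty$ for some $y\in C^p_{a,b-2}$. Replacing $u$ by $u+ty$, we may assume that $\xi\wedge u=0$. Then $u=\xi z$ by Lemma \ref{lereg}(ii).
\end{proof}

The proposition is the case $p=n+1$, $a=b=\kappa$ of the following statement.

\begin{claim}\label{claiminduction}
For $p\leq n+1$ and $b\leq\kappa+c$, the map
$$L^p_{b-a}\oplus C^{p-1}_{a,b-\kappa}\rightarrow Z^p_{a,b},\qquad(\zeta,z)\mapsto\zeta+\partial z,$$
is bijective.
\end{claim}

We argue by induction on $p$, for all values of the constants at once. There is nothing to prove for $p<0$. The claim for $p-1$ has two consequences, valid for any constant $c'$:

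(a) $\partial$ is injective on $C^{p-1}_{a,b}$ for $b\leq c'$;

(b) in degrees $b\leq\kappa+c'$, the module $\bigoplus_bZ^{p-1}_{a,b}$, with the action of the $t_i$, coincides with a free graded $S$-module.

Suppose that $\zeta+\partial z=0$. Applying $\delta$ gives $\partial\delta z=0$, so $\delta z=0$ by (a). By Claim \ref{claimlocal}, $z$ comes from $L^{p-1}_{b-\kappa-a}=0$. Thus $z=0$, and then $\zeta=0$. This proves injectivity.

For surjectivity, we first establish:

\vspace{0.2cm}

(*) {\it If $\gamma'\in Z^p_{a,b'}$ with $b'\leq2\kappa+c$, and if all the $t_i\gamma'$ lie in ${\rm Im}\,\partial$, then $\gamma'$ lies in ${\rm Im}\,\partial$.}

\vspace{0.2cm}

Write $t\gamma'=\partial u$ with $u\in\C^N\otimes C^{p-1}_{a,b'+1-\kappa}$. The components of $t\wedge u$ lie in $Z^{p-1}_{a,b'+2-\kappa}$, and $t\wedge(t\wedge u)=0$. By (b), $t\wedge u=t\wedge u'$ for some $u'$ with $\partial u'=0$. Replacing $u$ by $u-u'$, we may assume that $t\wedge u=0$. By (\ref{eqkoszul}) with $i=1$, $u=tu''$. Then $t(\gamma'-\partial u'')=0$, and (\ref{eqkoszul}) with $i=0$ gives $\gamma'=\partial u''$. This proves (*).

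Now let $\gamma\in Z^p_{a,b}$. For $Q\in S^{\kappa-1}$, consider
$$v=X_iQ\otimes X_j-X_jQ\otimes X_i\in W\otimes S^1.$$
It is a section of $\cG(1)$. Put $(h\gamma)(s)=\gamma(v\wedge s)$. The Leibniz rule for the $\iota_\nu$ gives
$$\partial h+h\partial=Q(t)\,\delta_{ij}.$$
So $Q(t)\delta_{ij}\gamma\in{\rm Im}\,\partial$ for all $Q$ of degree $\kappa-1$. By (*) and descending induction on the degree of $Q$, we get
$$\delta\gamma=\partial{\bf z},\qquad{\bf z}\in\bw^2\C^N\otimes C^{p-1}_{a-1,b+1-\kappa}.$$
As $t\wedge\delta=\xi\wedge\delta=0$, it follows from (a) that $t\wedge{\bf z}=\xi\wedge{\bf z}=0$. By Claim \ref{claimdivide}, ${\bf z}=\delta z$. Then $\delta(\gamma-\partial z)=0$, and Claim \ref{claimlocal} shows that $\gamma-\partial z$ comes from $L^p_{b-a}$. This proves Claim \ref{claiminduction} and the proposition.
\end{proof}

\begin{rema}\label{remabounded}{\rm We have
$$H^0(\bw^{n+1}\cD^*)=\bigoplus_{j=0}^{n+1}\bw^{n+1-j}W^*\otimes\Big(\bw^j\C^N\otimes S^{j(n+1)}\Big),$$
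and the spaces in parentheses do not depend on $d$. Hence $\zeta=\sum_k\alpha_k\wedge\beta_k$ with a \emph{bounded} number of terms, where the $\alpha_k$ are homogeneous elements of $\bw^\bullet W^*$ and the $\beta_k$ are forms on the summand $\cO(-n-1)^N$ of $\cD$. This is all that we will use about $\zeta$.}
\end{rema}

\subsection{A complete family of generating subspaces}

We put
$$m=\lfloor\kappa/4\rfloor,\qquad k_0=\lfloor m/n\rfloor-1.$$

\begin{Defi}
A subspace $F\subset W$ is generating if $F\otimes S^{k_0}\rightarrow R^{\kappa+k_0}$ is surjective.
\end{Defi}

By Lemmas \ref{leregG} and \ref{lereg}, $\bw^n\cG_F$ is $m$-regular for any linear map $F\rightarrow W$ whose image is generating.

\begin{prop}\label{propfamily}
There is a constant $r$ such that the following holds for every constant $c$, for $d$ large and $f$ general. There exist subspaces $V_1,\ldots,V_r\subset W$, in direct sum and of dimension $>c$, such that for any choice of nonzero vectors $p_i\in V_i$, every subspace of codimension $\leq n$ of $\langle p_1,\ldots,p_r\rangle$ is generating.
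\end{prop}

The point is that $r$ does not depend on $c$.

\begin{proof}
We may take $c$ to be a positive integer. Let $\tau=5nN$. Write $\kappa=q\tau+\ell$, with $\ell$ bounded and $\ell>(n+1)(c+1)$. For each monomial $M$ of degree $\tau$ and each pair $i<j$, divide the monomials
$$M^qX_i^aX_j^{\ell-a},\qquad0<a<\ell,$$
into $n+1$ groups of more than $c$ elements. As $q>\ell$, the monomials obtained from different data $(M,i,j,a)$ are distinct. Let $V_1,\ldots,V_r$ be the spans of all these groups. Their number depends only on $n$.

The data $([p_1],\ldots,[p_r],F)$, with $F$ of codimension $n$ in $\langle p_1,\ldots,p_r\rangle$, form a projective variety. The required property is therefore open in $f$, and it suffices to prove it for the Fermat polynomial, for which $J=(X_i^{d-1})_i$. The set of data for which $F$ is not generating is then closed and stable under the diagonal torus. If it is not empty, it contains a fixed point. At a fixed point, the $p_i$ are monomials and $F$ is spanned by all but $n$ of them. So for each $(M,i,j)$, the space $F$ contains a monomial dividing $M^q(X_iX_j)^\ell$.

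For large $d$, we have $k_0\geq Nq+\ell$ and $k_0-n\geq(n+1)\ell$. Consider a monomial of degree $\kappa+k_0$ which is not in $J$. Its largest exponent is at most $d-2=\kappa+n$, so the others add up to at least $k_0-n$. Hence it is divisible by $(X_iX_j)^\ell$ for some $i<j$. The quotient has degree $q\tau+k_0-\ell\geq q(\tau+N)$, so it is divisible by $M^q$ for some monomial $M$ of degree $\tau$. Thus $F$ is generating at every fixed point, which concludes the proof.
\end{proof}

\subsection{Serre duality and the Jacobian ring}

Let $\cE=(\bw^n\cG_0)(\kappa)$. The bundle $\cG_0$ has rank $n+1$ and determinant $\cO(-(n+1)N-\kappa)$. Hence $\cE^*\cong\cG_0((n+1)N)$, and we have an exact sequence
\begin{equation}\label{eqE}
0\rightarrow\cE^*\rightarrow\cO(nN+1)^N\rightarrow\cO(nN+d)\rightarrow0,\qquad\Theta\mapsto\Theta f.
\end{equation}
By Serre duality, there are isomorphisms, compatible with the action of $S$,
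\begin{equation}\label{eqdualE}
H^n(\PP,\cE(-j))^*=H^1(\PP,\cE^*(j-N))=R^{\kappa+nN+j}.
\end{equation}

\begin{lemm}\label{letrace}
Let $Z=\{g=0\}$ be a hypersurface of degree $d'$. Let $\Theta\in(S^{nN+1})^N$ satisfy $\Theta f=gg'$, so that $\Theta$ gives a section of $\cE^*_{|Z}$. Then the transpose of
$$H^n(\PP,\cE(-j))\rightarrow H^n(Z,\cO_Z(-j)),\qquad\gamma\mapsto\Theta\cdot\gamma_{|Z},$$
sends the section of $\omega_Z(j)$ defined by $A\in S^{d'-N+j}$ to $\pm Ag'\in R^{\kappa+nN+j}$.
\end{lemm}

\begin{proof}
The transpose of restriction to $Z$ is the connecting map
$$H^0(Z,\cE^*(d'-N+j)_{|Z})\rightarrow H^1(\PP,\cE^*(j-N)).$$
Applying the snake lemma to multiplication by $g$ on (\ref{eqE}), we see that it sends $A\Theta$ to $\pm A\,\Theta f/g$.
\end{proof}

\section{Adjoint forms and the map to projective space}\label{secadjoint}

From now on $f$ is very general, and $Y$ and $\phi$ are as in Theorem \ref{theomap}. As $\phi$ is injective and $h^{n,0}(Y)\leq h^{n,0}(X)$, it induces an isomorphism
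\begin{equation}\label{eqisoforms}
\phi:W=H^0(X,K_X)\cong H^0(Y,K_Y).
\end{equation}
We fix families $\cX\rightarrow B$ and $\cY\rightarrow B$ as in Lemma \ref{lespread}, and identify $T_{B,0}$ with $S^d$. Put $P_0=X_0^N$ and $P_1=X_1^N$. The constructions below depend on a choice of $P\in\{P_0,P_1\}$.

\subsection{The adjoint map}

We embed $W$ in $T_{B,0}$ by multiplication by $P$, as in (\ref{eqsubfamily}). Let $\cT$ be the inverse image of $W$ in $T_{\cY|Y}$, so that
\begin{equation}\label{eqT}
0\rightarrow T_Y\rightarrow\cT\rightarrow W\otimes\cO_Y\rightarrow0.
\end{equation}
For $(w,\theta)\in\cG$, the pair $(Pw,P\theta)$ defines a tangent vector to $S^d\times\PP$ which, along $X$, is tangent to the universal hypersurface. This gives a map
\begin{equation}\label{eqGtoT}
\cG_{|X}\rightarrow T_{\cX|X}.
\end{equation}
On $\PP\times Y$, consider the vector bundle $\cG_\cT=\cG\times_W\cT$. By (\ref{eqGtoT}), its restriction to $X\times Y$ maps to the tangent bundle of $\cX\times_B\cY$.

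By Poincar\'e duality, $\phi$ is a class of type $(n,n)$ in $H\otimes H^n(Y,\Q)\subset H^{2n}(X\times Y,\Q)$, and it is monodromy invariant over $B$. By Deligne's invariant cycle theorem \cite{deligne}, it is the restriction of a class of type $(n,n)$ on a smooth projective compactification of $\cX\times_B\cY$. We restrict the corresponding Dolbeault class to $H^n(X\times Y,\bw^n\cG_\cT^*)$, and apply the connecting map of the divisor $X\times Y\subset\PP\times Y$. We obtain a class
$$\Phi\in H^{n+1}(\PP\times Y,(\bw^n\cG_\cT^*)(-d)).$$

The class $\Phi$ transfers syzygies to $Y$, as follows. The exact sequence $0\rightarrow T_Y\rightarrow\cG_\cT\rightarrow\cG\rightarrow0$ gives an inclusion
$$\bw^p\cG\subset\bw^{p+n}\cG_\cT\otimes K_Y,\qquad s\mapsto(s\wedge u)\otimes u^{-1},$$
where $u$ is a local generator of $\bw^nT_Y$. Given $s\in G^p_\kappa$, we apply this inclusion, contract on the right with $\Phi$, and project $\bw^p\cG_\cT$ to $\bw^p\cT$. As $\cO(\kappa-d)=K_\PP$, the result is an element
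$$\Phi_*s\in H^{n+1}\big(\PP\times Y,K_\PP\boxtimes(\bw^p\cT\otimes K_Y)\big)=H^0(Y,\bw^p\cT\otimes K_Y).$$
Left and right contractions commute, and the $\iota_\nu$ kill $T_Y$. Hence
\begin{equation}\label{eqcommute}
\iota_\nu\Phi_*s=\Phi_*\iota_\nu s.
\end{equation}
For $p=0$, only the component of $\phi$ in $H^n(\cO_X)\otimes H^0(K_Y)$ intervenes. After rescaling $\Phi$, we may thus assume that $\Phi_*$ is the map (\ref{eqisoforms}) on $G^0_\kappa=W$.

Let ${\rm vol}$ be a generator of $\det W$, and let $p=\dim W-1$. The section
$$s_0=\sum_\nu\iota_\nu{\rm vol}\otimes w_\nu\in\bw^{p}W\otimes S^\kappa$$
is killed by $\sum w_\nu\iota_\nu$, so it lies in $G^p_\kappa$. Since $\det\cT\cong K_Y^{-1}$, we can view $\Phi_*s_0$ as a form
$$\eta\in H^0(Y,\bw^{n+1}\cT^*).$$
By (\ref{eqcommute}), the image of $\Phi_*s_0$ in $\bw^pW\otimes H^0(K_Y)$ is $\sum\iota_\nu{\rm vol}\otimes\phi(w_\nu)$. Changing the sign of $\eta$ if necessary, we therefore have
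\begin{equation}\label{eqeta}
\eta(w\wedge u)=(-1)^n\phi(w)(u)\qquad\mbox{for }w\in W,\ u\in\bw^nT_Y.
\end{equation}
Using (\ref{eqisoforms}), we define the \emph{adjoint map} $\mu:G^{n+1}_\kappa\rightarrow W$ by
\begin{equation}\label{eqadjoint}
\phi(\mu(s))=\langle\eta,\Phi_*s\rangle\in H^0(Y,K_Y).
\end{equation}

\begin{lemm}\label{lecocycle}
The adjoint map satisfies (\ref{eqcocycle}).
\end{lemm}

\begin{proof}
Let $s\in G^{n+2}_\kappa$. Contracting $\Phi_*s$ on the right with $\eta$ gives a section of $\cT\otimes K_Y$. By (\ref{eqcommute}), its image in $W\otimes H^0(K_Y)$ is $\sum w_\nu\otimes\phi(\mu(\iota_\nu s))$. This tensor is thus killed by the connecting map
$$W\otimes H^0(K_Y)\rightarrow H^1(T_Y\otimes K_Y)=H^{n-1,1}(Y)$$
of (\ref{eqT}), which is the infinitesimal variation of Hodge structure of $\cY$. As $\phi$ is an injective morphism of variations of Hodge structure, (\ref{eqivhs}) gives $P\sum w_\nu\mu(\iota_\nu s)=0$ in $R^{\kappa+d}$. Since $N\geq4$, multiplication by $P$ is injective on $R^{2\kappa}$ by (\ref{eqlefschetz}).
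\end{proof}

Proposition \ref{propsymm} and Remark \ref{remabounded} now provide $z$ and $\zeta=\sum\alpha_k\wedge\beta_k$ satisfying (\ref{eqmu}).

\subsection{Isotropic subspaces}

Let $l=\kappa-m$, and let $\mathcal A\subset S^l$ be the set of monomials $X_i^{l-1}X_j$. Consider the polynomials $Q\in S^m$ such that $AQ$, for every $A\in\mathcal A$, is killed by all the $\alpha_k$ of degree $1$, for both choices of $P$. They form a subspace of bounded codimension in $S^m$. Its dimension exceeds $\dim S^{m-1}$, so it has no fixed factor and contains two coprime nonzero elements $Q_0$ and $Q_1$. We put
$$W_0=\langle AQ_0,\,AQ_1\ :\ A\in\mathcal A\rangle\subset W.$$
This space has bounded dimension. We define a rational map
\begin{equation}\label{eqpsi}
\psi:Y\dashrightarrow\PP,\qquad\psi=\big[\phi(X_0^{l-1}X_jQ_0)\big]_{0\leq j\leq n+1}.
\end{equation}
Note that $W_0$ and $\psi$ are the same for the two choices of $P$.

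Let $y\in Y$ and $U=T_{Y,y}$. Choose a generator $u$ of $\bw^nU$ and a splitting $\cT_y=W\oplus U$. Define $\lambda\in W^*$ by $\lambda(w)=\phi(w)(u)$. The splitting identifies $\cG_{\cT|\PP\times y}$ with $\cG\oplus(U\otimes\cO)$. Restricting $\Phi$ to the first summand gives
$$e\in H^{n+1}(\PP,(\bw^n\cG^*)(-d))=(G^n_\kappa)^*.$$

\begin{Defi}
A subspace $F\subset W$ is isotropic at $y$, for the given splitting, if $\eta_y$ and the $\alpha_k$ of degree $\geq2$ vanish on all exterior products of vectors of $W_0+F+U$ having at least one factor in $F$.
\end{Defi}

Here the $\alpha_k$ are regarded as forms on $\cT_y$. By (\ref{eqeta}), $\lambda$ vanishes on any isotropic subspace.

\begin{lemm}\label{lekey}
Let $F$ be isotropic at $y$. Let $v=\sum w_\nu\otimes v_\nu$ be an element of $W_0\otimes S^j$ such that $\sum w_\nu v_\nu=0$, and put $\lambda(v)=\sum\lambda(w_\nu)v_\nu\in S^j$. Then
$$(e-z)\big(\lambda(v)\,s\big)=0\qquad\mbox{for all }s\in H^0(\PP,(\bw^n\cG_F)(\kappa-j)).$$
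\end{lemm}

\begin{proof}
We view $v$ as a section of $\cG(j)$, and evaluate both sides of (\ref{eqadjoint}) at $y$, for the element $v\wedge s\in G^{n+1}_\kappa$.

By construction, $\Phi_*(v\wedge s)(y)$ is a sum of exterior products of $n+1$ vectors of $W_0$, $F$ and $U$, with at most one factor coming from $W_0$. The terms with no factor from $F$ arise by contracting $\Phi$ with all the factors of $s$ in $v\wedge s\wedge u$. Their sum is
$$(-1)^n\sum_\nu e(v_\nu s)\,(w_\nu\wedge u)\otimes u^{-1}.$$
The other terms are killed by $\eta_y$. By (\ref{eqeta}), we get
$$\lambda(\mu(v\wedge s))=e(\lambda(v)s).$$

On the other hand, $\langle\zeta,v\wedge s\rangle=0$. Indeed, the contraction of $v$ with $\beta_k$ is zero. Its contraction with $\alpha_k$ vanishes on $F$, by the choice of $W_0$ if $\deg\alpha_k=1$, and by isotropy if $\deg\alpha_k\geq2$. Let $\iota_\lambda=\sum\lambda(w_\nu)\iota_\nu$. As $\lambda_{|F}=0$, we have $\iota_\lambda s=0$, and (\ref{eqmu}) gives
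$$\lambda(\mu(v\wedge s))=z(\iota_\lambda(v\wedge s))=z(\lambda(v)s).\qedhere$$
\end{proof}

\subsection{The trace map}

For a smooth projective birational model $Y'\rightarrow Y$ on which $\psi$ is a morphism, we write $\cO_{Y'}(1)=\psi^*\cO(1)$, and we still denote by $\phi$ the induced map to $H^n(Y',\Q)$. A section $\sigma$ of $\psi^*\cE^*$ defines maps
$$H^n(\PP,\cE(-j))\rightarrow H^n(Y',\cO_{Y'}(-j)),\qquad\gamma\mapsto\sigma\cdot\psi^*\gamma.$$
By (\ref{eqdualE}), their transposes are maps
$$\Tr_\sigma:H^0(Y',K_{Y'}(j))\rightarrow R^{\kappa+nN+j},$$
which together form a morphism of $S$-modules.

\begin{prop}\label{proptrace}
There is a model $Y'$ as above with the following properties.

(i) For $P\in\{P_0,P_1\}$, there is a section $\sigma_P\in H^0(Y',\psi^*\cE^*)$ such that
$$\Tr_{\sigma_P}(\phi(A))=AP^n\quad\mbox{for all }A\in W.$$

(ii) For $Q\in\{Q_0,Q_1\}$, there is a section $\rho_Q\in H^0(Y',K_{Y'}(-l))$ such that
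$$\phi(AQ)=\psi^*A\cdot\rho_Q\quad\mbox{for all }A\in\mathcal A.$$
\end{prop}

\begin{proof}
The assertions persist on higher models, so we can treat each $P$ separately.

\vspace{0.2cm}

{\it Step 1. A bundle of isotropic subspaces.} Split (\ref{eqT}) at the generic point of $Y$. Let $V_1,\ldots,V_r$ be as in Proposition \ref{propfamily}. We choose successively nonzero vectors $p_i\in V_i\otimes\C(Y)$ such that the contractions of $p_i$ with $\eta$ and with the $\alpha_k$ of degree $\geq2$ vanish on
$$W_0+\langle p_1,\ldots,p_{i-1}\rangle+T_Y.$$
These are linear conditions on $p_i$. Their number is at most $2^{\dim W_0+r+n}$ times the number of forms, hence at most a constant $c$. As $r$ does not depend on $c$, we can assume $\dim V_i>c$, and the choice is possible. The space $\langle p_1(y),\ldots,p_r(y)\rangle$ is then isotropic at the general point $y$. The splitting lifts it to an $r$-dimensional subspace of $\cT_y$.

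Choose $Y'$ so that $\psi$ and the maps $[p_i]:Y'\rightarrow\PP(V_i)$ are morphisms, and so that these lifts extend to a subbundle $\cF$ of rank $r$ of the pull-back of $\cT$. At \emph{every} point $y\in Y'$, the map $\cF_y\rightarrow W$ has a kernel of dimension $\leq n$, and its image lies in the $r$-dimensional space $\langle p_1(y),\ldots,p_r(y)\rangle$. This image is therefore generating, and $\bw^n\cG_{\cF_y}$ is $m$-regular.

\vspace{0.2cm}

{\it Step 2. Localization along the graph of $\psi$.} On $\PP\times Y'$, put $\cG_\cF=\cG\times_W\cF$ and $\mathcal V=(\bw^n\cG_\cF)(\kappa)$. We have $\cG_0\subset\cG_\cF\subset\cG_\cT$, so $\cE\subset\mathcal V$. Let $\pi$ be the projection to $Y'$, and let $\Gamma=(\psi,{\rm id}):Y'\rightarrow\PP\times Y'$. By Step 1, $R\pi_*\mathcal V$ is a vector bundle $\mathcal N$ placed in degree $0$, its formation commutes with base change, and the evaluation map
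$${\rm ev}:\mathcal N\rightarrow\Gamma^*\mathcal V$$
is surjective.

We view $z$ as a class in $H^{n+1}(\PP,(\bw^n\cG^*)(-d))$. Pulling back $\Phi$ and $z$, we get a class $\Phi-z\in H^{n+1}(\PP\times Y',\mathcal V^*\otimes K_\PP)$. Cup-product with it is a morphism
$$\epsilon:\mathcal N=R\pi_*\mathcal V\rightarrow R\pi_*K_\PP[n+1]=\cO_{Y'}.$$
At a general point $y$, with $F=\langle p_1(y),\ldots,p_r(y)\rangle$, it is the restriction of $e-z$ to $H^0((\bw^n\cG_F)(\kappa))$. We apply Lemma \ref{lekey} to the elements
$$v=X_0^{l-1}X_iQ_0\otimes X_j-X_0^{l-1}X_jQ_0\otimes X_i.$$
By (\ref{eqpsi}), the linear forms $\lambda(v)$ span $\mathfrak m_{\psi(y)}$. By Lemma \ref{lereg}(iii), $\epsilon$ vanishes on ${\rm Ker}\,{\rm ev}$ at the general point. It thus vanishes on ${\rm Ker}\,{\rm ev}$ everywhere, and
\begin{equation}\label{eqfactor}
\epsilon=\widetilde\sigma\circ{\rm ev}\qquad\mbox{for some }\widetilde\sigma\in H^0(Y',\Gamma^*\mathcal V^*).
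\end{equation}
Let $\sigma\in H^0(Y',\psi^*\cE^*)$ be the restriction of $\widetilde\sigma$ to $\psi^*\cE$.

\vspace{0.2cm}

{\it Step 3. Proof of (i).} A class $\gamma\in H^n(\PP,\cE)$ defines a class in $H^n(\PP\times Y',\mathcal V)=H^n(Y',\mathcal N)$. Applying (\ref{eqfactor}) to it, we get
$$\pi_*\big((\Phi-z)\cup\gamma\big)=\pm\,\sigma\cdot\psi^*\gamma\quad\mbox{in }H^n(Y',\cO_{Y'}).$$
The class $z\cup\gamma$ is pulled back from $H^{2n+1}(\PP,K_\PP)=0$. To compute $\Phi\cup\gamma$, note that (\ref{eqGtoT}) sends $\cG_{0|X}$ to $T_X$, and so induces
$$\sigma_X:\cE_{|X}\rightarrow\bw^nT_X\otimes K_X=\cO_X.$$
The restriction of $\Phi$ to $\bw^n\cG_0$ thus depends only on the component of $\phi$ in $H^0(K_X)\otimes H^n(\cO_Y)$, which is the map $\phi:H^n(\cO_X)\rightarrow H^n(\cO_Y)$. By the projection formula, there is a scalar $c_1\neq0$ such that
\begin{equation}\label{eqglobal}
\sigma\cdot\psi^*\gamma=c_1\,\phi(\sigma_X\cdot\gamma_{|X})\quad\mbox{for all }\gamma\in H^n(\PP,\cE).
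\end{equation}

The map $\cG_{0|X}\rightarrow T_X$ is multiplication by $P$, followed by the surjection $\cG_0(N)_{|X}\rightarrow T_X$ whose kernel is generated by the Euler field $E=(X_0,\ldots,X_{n+1})$. Hence, in terms of (\ref{eqE}), $\sigma_X$ is a nonzero scalar multiple of $P^nE$. We now pair (\ref{eqglobal}) with $\phi(A)$, use (\ref{eqsimilitude}), and apply Lemma \ref{letrace} with $g=f$, $\Theta=P^nE$ and $g'=d\cdot P^n$. We find that $\Tr_\sigma(\phi(A))=c_2AP^n$ with $c_2\neq0$. This proves (i), with $\sigma_P=\sigma/c_2$.

\vspace{0.2cm}

{\it Step 4. Proof of (ii).} By (i) and (\ref{eqlefschetz}), $\sigma\neq0$. So $\widetilde\sigma$ is nonzero at the general point $y$. We apply Lemma \ref{lekey} to
$$v=AQ\otimes A'-A'Q\otimes A,\qquad A,A'\in\mathcal A.$$
The bundle $(\bw^n\cG_F)(\kappa-l)=(\bw^n\cG_F)(m)$ is globally generated, so (\ref{eqfactor}) shows that $\lambda(v)$ vanishes at $\psi(y)$. In other words,
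$$\phi(AQ)\cdot\psi^*A'=\phi(A'Q)\cdot\psi^*A.$$
The elements of $\mathcal A$ have no common zero. Hence the sections $\phi(AQ)/\psi^*A$, defined where $\psi^*A\neq0$, glue to a global section $\rho_Q$.
\end{proof}

\section{Proof of the main theorems}\label{secproof}

\subsection{Proof of Theorem \ref{theomap}}

We keep the notation of Proposition \ref{proptrace} and write $\Tr_P=\Tr_{\sigma_P}$.

\begin{lemm}\label{leinjective}
Let $P\in\{P_0,P_1\}$ and $Q\in\{Q_0,Q_1\}$.

(a) $\Tr_P$ is injective on $H^0(Y',K_{Y'}(j))$ for $j\leq0$.

(b) $\Tr_P(\rho_Q)=QP^n$.

(c) The map $\psi^*:S^k\rightarrow H^0(Y',\cO_{Y'}(k))$ is injective for $k\leq l$.

(d) It is surjective for $k=nN+1$.
\end{lemm}

\begin{proof}
(a) For $j=0$, this follows from Proposition \ref{proptrace}(i), (\ref{eqisoforms}) and (\ref{eqlefschetz}). The general case follows by multiplying by a power of $\psi^*X_0$, which is nonzero by (\ref{eqpsi}).

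(b) We have $X_0^l\,\Tr_P(\rho_Q)=\Tr_P(\phi(X_0^lQ))=X_0^lQP^n$, and we can cancel $X_0^l$ by (\ref{eqlefschetz}).

(c) If $\psi^*D=0$, then $DQP^n=\Tr_P(\psi^*D\cdot\rho_Q)=0$ in $R$. As $\deg DQ\leq\kappa$, (\ref{eqlefschetz}) gives $D=0$.

(d) Let $s\in H^0(Y',\cO_{Y'}(nN+1))$. Put
$$D_{P,Q}=\Tr_P(s\rho_Q)\in R^{m+2nN+1}=S^{m+2nN+1}.$$
By (b), $\Tr_P$ kills the section $\big(\psi^*(QP^n)\,s-\psi^*D_{P,Q}\big)\rho_Q$ of $K_{Y'}(m+2nN+1-l)$. This twist is negative, so (a) gives
\begin{equation}\label{eqfraction}
\psi^*(QP^n)\,s=\psi^*D_{P,Q}.
\end{equation}
For two choices $(P,Q)$ and $(P',Q')$, the polynomial $Q'P'^nD_{P,Q}-QP^nD_{P',Q'}$ thus pulls back to zero. Its degree is $2m+3nN+1\leq l$, so it is zero by (c). Hence the fraction $D_{P,Q}/(QP^n)$ does not depend on $(P,Q)$. The four polynomials $QP^n$ have no common factor, so this fraction is a polynomial $D$. By (\ref{eqfraction}) and (c), $s=\psi^*D$.
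\end{proof}

\begin{prop}\label{propimage}
The image $Z=\psi(Y')$ is a hypersurface of degree $\leq d$, and the map $\psi^*:H^n(Z,\cO_Z)\rightarrow H^n(Y',\cO_{Y'})$ is nonzero.
\end{prop}

\begin{proof}
By (\ref{eqE}) and Lemma \ref{leinjective}(d), we have $\sigma_P=\psi^*\Theta_P$, where $\Theta_P\in(S^{nN+1})^N$ and $\Theta_Pf$ vanishes on $Z$. So the map $\gamma\mapsto\sigma_P\cdot\psi^*\gamma$ factors as
$$H^n(\PP,\cE(-j))\stackrel{\Theta_P}{\longrightarrow}H^n(Z,\cO_Z(-j))\stackrel{\psi^*}{\longrightarrow}H^n(Y',\cO_{Y'}(-j)).$$
For $j=0$, the composite is nonzero by Lemma \ref{leinjective}(a). This proves the second assertion, and shows that $\dim Z=n$.

Let $g$ be the equation of $Z$, of degree $d'$, and write $\Theta_Pf=gg'_P$. Take $j=-l$. The transpose of $\psi^*$ sends $\rho_{Q_0}$ to an element
$$A\in H^0(Z,\omega_Z(-l))=S^{d'-N-l},$$
which does not depend on $P$. By Lemmas \ref{letrace} and \ref{leinjective}(b),
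$$Q_0P^n=\pm Ag'_P\quad\mbox{in }R^{m+nN}=S^{m+nN}.$$
This holds for both $P_0$ and $P_1$, so $A$ divides $Q_0$. Therefore $d'-N-l\leq m$, that is, $d'\leq d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theomap}]
Blowing up further, we can assume that $Y'$ maps to a desingularization $\widetilde Z$ of $Z$. Then $H^n(\widetilde Z,\Q)$ is a sub-Hodge structure of $H^n(Y',\Q)$. By Proposition \ref{propimage}, it has a nonzero part of type $(0,n)$. As $H^{0,n}(Y')\subset\phi(H)\otimes\C$ and $\phi(H)$ is simple, $H^n(\widetilde Z,\Q)$ contains $\phi(H)$. By Lemma \ref{lesingular}, $Z\cong X$.

We thus obtain a dominant rational map $\psi:Y\dashrightarrow X$. It is a morphism, because $Y$ is smooth and $X$ contains no rational curve \cite{clemens}. The simple Hodge structures $\psi^*H$ and $\phi(H)$ both contain $H^{n,0}(Y)$, so they are equal. As the endomorphism ring of $H$ is $\Q$, $\phi$ is a rational multiple of $\psi^*$.
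\end{proof}

\subsection{Proof of Theorem \ref{theomain}}

It remains to show that $\psi$ has degree $1$ when $b_n(Y)=b_n(X)$. We use the positivity of Euler characteristics of perverse sheaves. For varieties with nef cotangent bundle this positivity is proved in \cite{lmw}, and a logarithmic version is applied to covers in \cite{amp}. We do not have nefness here. We replace it with the twisted vector fields on the universal hypersurface used by Clemens \cite{clemens} and Voisin \cite{voisinclemens}.

\begin{lemm}\label{leeuler}
Let $X$ be very general of large degree. A perverse sheaf $\mathcal M$ on $X$ whose support is all of $X$ satisfies $\chi(X,\mathcal M)>0$.
\end{lemm}

\begin{proof}
By Kashiwara's index theorem \cite{kashiwara}, $\chi(X,\mathcal M)$ is the intersection number of the zero section of $T^*X$ with the characteristic cycle of $\mathcal M$. This cycle is an effective combination of conormal varieties $T^*_ZX$, and it contains the zero section. Let $h=c_1(\cO_X(1))$. From $c(\Omega_X)=(1-h)^N/(1-dh)$ we get
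$$c_i(\Omega_X)=(d^i+O(d^{i-1}))\,h^i.$$
In particular, the zero section has positive self-intersection.

Let now $Z\subsetneq X$ be irreducible. Let $\Lambda$ be the projectivization of $T_Z^*X$, which has dimension $n-1$, and let $L$ be the first Chern class of the dual of the tautological subbundle. The contribution of $Z$ is
\begin{equation}\label{eqindex}
\int_\Lambda\sum_{i=0}^{n-1}c_i(\Omega_X)L^{n-1-i}=\sum_{j=0}^{n-1}\big(d^j+O(d^{j-1})\big)\int_\Lambda h^j(L+h)^{n-1-j},
\end{equation}
where the coefficients depend only on $n$ and $d$. It suffices to show that $L+h$ is nef on $\Lambda$.

The pairs $(f,Z)$ form countably many algebraic families $\mathcal Z\subset\cX\rightarrow B$. By generic smoothness and Noetherian induction, we may assume that each $B$ is smooth, that $\mathcal Z$ has a Whitney stratification whose strata are smooth over $B$, and that $B\rightarrow S^d$ is either smooth or not dominant. As $f$ is very general, our pair belongs to a family for which $B\rightarrow S^d$ is smooth. Up to a trivial summand, $T_{\cX|X}$ is then a quotient of the restriction to $X$ of
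$${\rm Ker}\,\big((S^d\otimes\cO_\PP)\oplus\cO_\PP(1)^N\rightarrow\cO_\PP(d)\big).$$
This kernel is $1$-regular, so $T_{\cX|X}(1)$ is globally generated.

Take the stratum containing the generic point of $Z$, and restrict its projectivized conormal bundle in $\cX$ to $X$. Let $\widetilde\Lambda$ be the closure. By Whitney's condition (a), every point of $\widetilde\Lambda$ is represented by a covector conormal to some stratum. The strata are transverse to $X$, so this covector has nonzero restriction to $T_X$. Restriction of covectors thus defines a surjective morphism $\widetilde\Lambda\rightarrow\Lambda$ which identifies the tautological bundles. On $\widetilde\Lambda$, the class $L+h$ is that of a quotient line bundle of $T_{\cX|X}(1)$. Hence it is nef, and (\ref{eqindex}) is nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theomain}]
Theorem \ref{theomap} gives a surjective morphism $\psi:Y\rightarrow X$. By the decomposition theorem \cite{bbd}, $R\psi_*\Q_Y[n]$ has a direct summand $\Q_X[n]\oplus\mathcal M$, where $\mathcal M$ is the intersection complex of a local system of rank $\deg\psi-1$, with finite monodromy, on a dense open set of $X$.

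Suppose that $\deg\psi>1$. By Lemma \ref{leeuler}, $H^{2i}(X,\mathcal M)\neq0$ for some $i$. The hard Lefschetz theorem for $\mathcal M$ then gives $H^0(X,\mathcal M)\neq0$. Thus
$$b_n(Y)\geq b_n(X)+\dim H^0(X,\mathcal M)>b_n(X),$$
contrary to the assumption. So $\psi$ is birational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coromain}]
(1) The manifold $Y$ has dimension $n$. Let us check that it is projective. If $n\geq3$, this follows from $h^{2,0}(Y)=0$. If $n=2$, then $H^2(Y,\Q)$ is the orthogonal sum of a copy of $H$ and of a line spanned by a Hodge class $\alpha$. By (\ref{eqsimilitude}), the real $(1,1)$-part of the first summand is negative definite. So $\alpha^2>0$, and $Y$ is projective by Kodaira's criterion for surfaces.

Theorem \ref{theomain} now gives a birational morphism $Y\rightarrow X$. As $b_2(Y)=b_2(X)$, it contracts no divisor. As $X$ is smooth, it is an isomorphism.

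(2) Either assumption implies that $\sum(-1)^i[H^i(Y,\Q)]=\sum(-1)^i[H^i(X,\Q)]$ in the Grothendieck group of polarizable Hodge structures. These form a semisimple category graded by the weight, so (1) applies.

(3) The transcendental Hodge structure of $X$ is $H$, and the surface $Y$ has the same geometric genus as $X$. Theorem \ref{theomap} gives a surjective morphism $\psi:Y\rightarrow X$. So $Y$ is of general type, and the Bogomolov--Miyaoka--Yau inequality for its minimal model $Y_{\rm min}$ gives
$$\deg\psi\cdot d(d-4)^2\leq K_{Y_{\rm min}}^2\leq9\chi(\cO_Y)\leq9\Big(1+\binom{d-1}{3}\Big).$$
For large $d$, this forces $\deg\psi=1$.
\end{proof}

\end{document}
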